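\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{introspaces}{Theorem \ref{thm:spaces}}
\newtheorem*{introorbifolds}{Theorem \ref{thm:orbifolds}}
\newtheorem*{intromain}{Theorem \ref{thm:main}}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
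\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aff}{\mathbb{A}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\title[The resolution property in arbitrary characteristic]{The resolution
property for smooth algebraic spaces and orbifolds\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth, quasi-separated algebraic space of finite type over an
arbitrary field has the resolution property if and only if its diagonal is
affine. This answers a question of Totaro for smooth algebraic spaces.
More generally, every regular quotient stack of finite type over a field
has the resolution property as soon as its diagonal is affine.
This includes all smooth, separated Deligne--Mumford stacks with trivial generic
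stabilizer, tame or wild.
\end{abstract}

\subjclass[2020]{Primary 14A20; Secondary 14F06, 14L30, 14B12}
\keywords{Resolution property, Algebraic space, Quotient stack, Jet bundle,
Positive characteristic}
\maketitle
\setcounter{secnumdepth}{1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A noetherian scheme or algebraic stack has the \emph{resolution property} if each
of its coherent sheaves is a quotient of a vector bundle.
On a regular scheme, this is what allows one to replace coherent sheaves by
bounded complexes of vector bundles.
Regular, separated schemes have the resolution property for a simple reason.
The complement of an affine open subscheme supports a Cartier divisor, so sums of
line bundles already suffice \cite[Expos\'e~II]{sga6}.
Thomason extended this argument to schemes with group actions \cite{thomason}.

For algebraic spaces the argument breaks down, since a point need not have any
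affine open neighborhood.
A smooth, proper algebraic space of dimension three may contain a curve on which
every line bundle has degree zero.
Bundles of higher rank are then indispensable, and it is not clear where to find
them.

The question is closely tied to the global structure of the space.
Totaro proved that a normal, noetherian algebraic stack with affine stabilizers
has the resolution property if and only if it is the quotient of a quasi-affine
scheme by a general linear group \cite[Theorem~1.1]{totaro}.
The normality assumption was later removed by Gross \cite{gross2017}.
In particular, such a stack has affine diagonal.
In the same article, Totaro asks whether this necessary condition is sufficient
when the stabilizers are finite.
Our first result answers the question for regular algebraic spaces over a field.

\begin{introspaces}
Let $X$ be a regular, quasi-separated algebraic space of finite type over a field.
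Then $X$ has the resolution property if and only if its diagonal is affine.
\end{introspaces}

The general results in the literature concern spaces of small dimension.
Separated surfaces have the resolution property by work of Schr\"oer--Vezzosi
\cite{sv} and Gross \cite{gross2012}.
Mathur extended this to algebraic spaces, and to normal tame stacks, of dimension
two \cite{mathur}.
Mathur and Schr\"oer obtained the resolution property, under mild hypotheses,
after removal of a closed subset of codimension at least three \cite{ms}.

For a smooth Deligne--Mumford stack with trivial generic stabilizer and finite
inertia, Totaro proved the resolution property under the assumption that the
coarse space is a scheme with affine diagonal \cite[Theorem~1.2]{totaro}.
We show that no assumption on a coarse space is needed, not even its existence.

\begin{introorbifolds}
Let $X$ be a smooth Deligne--Mumford stack of finite type over a field.
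Assume that $X$ has affine diagonal and contains a dense open substack which is an
algebraic space.
Then $X$ has the resolution property, and it is the quotient of a quasi-affine
scheme by a general linear group.
\end{introorbifolds}

\noindent
Note that the diagonal of a separated Deligne--Mumford stack is finite, and hence
affine.
Note also that the orders of the stabilizers may be divisible by the
characteristic.

Both theorems are special cases of a result which allows stabilizers of positive
dimension.
By a \emph{quotient stack} we mean the quotient of an algebraic space by a general
linear group.

\begin{intromain}
Let $X$ be a regular algebraic stack of finite type over a field.
Assume that $X$ is a quotient stack and has affine diagonal.
Then $X$ has the resolution property.
\end{intromain}

By Totaro's theorem, both assumptions are necessary for a stack with affine
stabilizers.
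We do not address the separate question of which stacks with non-trivial generic
stabilizer are quotient stacks.
That question is related to the surjectivity of the Brauer map \cite{ehkv}.

\subsection{Outline}
The proof has two steps.
Neither of them uses resolution of singularities or a compactification.

The first step takes care of points of codimension one.
In Section~\ref{sec:codim-one}, we construct a torsor $T \to X$ under a linear
algebraic group, together with two functions $c$ and $d$ on $T$.
The loci $c \neq 0$ and $d \neq 0$ are affine, and they cover $T$ up to codimension
two.
The torsor is obtained by killing classes in coherent cohomology, much as in
Jouanolou's construction \cite{jouanolou}.

The second step is a purity statement, Theorem~\ref{thm:frames}.
It says that the bundle of $N$-jets of coordinate systems on such a space $T$ is
quasi-affine when $N$ is large.
Jet bundles were used by Edidin, Hassett, Kresch and Vistoli to get rid of
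stabilizers \cite[Theorem~2.18]{ehkv}.
Here they serve to turn an algebraic space into a scheme.

The idea is as follows.
There is a morphism from $T$ to an affine scheme $Y$ which is an open immersion
outside a subset of codimension two.
It may contract that subset.
A formal coordinate system on $T$, however, is determined by its composition with
$T \to Y$, by Hartogs' theorem.
In Section~\ref{sec:frames}, we show that every sufficiently small perturbation of
this composition again comes from a formal coordinate system.
In Section~\ref{sec:quasi-affine}, we deduce that the space of formal coordinate
systems is locally integral over the affine scheme of formal discs in $Y$.

The main theorems are proved in Section~\ref{sec:main}.
The general facts that we need are collected in Section~\ref{sec:preliminaries}.

\section{Preliminaries}
\label{sec:preliminaries}

This section contains our conventions, the relation between the resolution property
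and quotient presentations, and three criteria for an algebraic space to be affine.

\subsection{Conventions}
Algebraic spaces and algebraic stacks are understood in the sense of \cite{stacks}.
All those which occur below are quasi-compact and quasi-separated.
In particular, the cohomology of quasi-coherent sheaves on them commutes with
filtered colimits.
The underlying topological space of $X$ is denoted by $|X|$.
If $f$ is a global function on $X$, then $X_f$ is the open locus where $f$ is
invertible.
For a quasi-coherent sheaf $\FF$, we have $H^i(X_f, \FF) = H^i(X, \FF)_f$.

We work over a field $k$.
A \emph{linear algebraic group} is a smooth, affine group scheme over $k$.
A \emph{vector bundle} is a locally free sheaf of finite rank.
The empty set has infinite codimension.

\subsection{Quotient stacks}
An algebraic stack $X$ is a \emph{quotient stack} if it admits a $\GL_r$-torsor
$Z \to X$ such that $Z$ is an algebraic space.
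If $G$ is an affine group scheme of finite type over $k$ which acts on an algebraic
space $Z$, then $[Z/G]$ is a quotient stack.
This is seen by choosing an embedding $G \subset \GL_r$.

\begin{lemma}
\label{lem:easy}
Let $X$ be an algebraic stack of finite type over $k$.
Assume that there is a torsor $W \to X$ under a linear algebraic group $H$ such that
$W$ is a quasi-affine scheme.
Then $X$ has the resolution property.
\end{lemma}
\begin{proof}
A coherent sheaf on $X$ corresponds to an $H$-equivariant coherent sheaf $\FF$ on
$W$.
Since $W$ is quasi-affine, finitely many global sections generate $\FF$.
They lie in a finite dimensional subrepresentation $V \subset \Gamma(W, \FF)$.
The equivariant surjection $V \otimes_k \OO_W \to \FF$ descends to $X$.
\end{proof}

The converse is much deeper.
We only use it to complete the statements of Theorems~\ref{thm:spaces}
and~\ref{thm:orbifolds}.

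\begin{theorem}[{\cite[Theorem~1.1, Proposition~1.3]{totaro}}]
\label{thm:totaro}
Let $X$ be a normal, noetherian algebraic stack with affine stabilizers.
If $X$ has the resolution property, then $X \cong [W/\GL_r]$ for a quasi-affine
scheme $W$, and $X$ has affine diagonal.
\end{theorem}

\subsection{Criteria for affineness}
We will pass to limits of torsors, which are not noetherian.
The following results are valid in that generality.

\begin{theorem}
\label{thm:criteria}
Let $X$ be a quasi-compact and quasi-separated algebraic space.
\begin{enumerate}
\item \label{it:serre}
If $H^1(X, \FF) = 0$ for all quasi-coherent sheaves $\FF$, then $X$ is an affine
scheme.
\item \label{it:limit}
Assume that $X$ is the limit of a cofiltered system $(X_i)$ of quasi-compact and
quasi-separated algebraic spaces with affine transition morphisms.
If $X$ is an affine (resp.\ quasi-affine) scheme, then so is $X_i$ for all
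sufficiently large $i$.
\item \label{it:homeo}
A separated universal homeomorphism from $X$ to a scheme is integral, and in
particular affine.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorem~8.7]{rydh2015} for \ref{it:serre},
\cite[Theorem~C]{rydh2015} for \ref{it:limit}, and
\cite[Corollary~5.22]{rydh2010} for \ref{it:homeo}.
\end{proof}

\section{Torsors which are schemes in codimension one}
\label{sec:codim-one}

A smooth algebraic space with affine diagonal may fail to be a scheme even at
points of codimension one.
In this section, we remove that difficulty by passing to a torsor.
We start by choosing two divisors.

\begin{lemma}
\label{lem:divisors}
Let $Z$ be a smooth algebraic space of finite type over $k$ with affine diagonal.
Then there are effective Cartier divisors $D$ and $E$ on $Z$, without common
components, such that $Z \setminus D$ and $D \setminus E$ are affine schemes.
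\end{lemma}
\begin{proof}
Every noetherian algebraic space contains a dense, affine open subscheme.
Choose one in $Z$, and let $D$ be its complement with the reduced structure.
The inclusion $Z \setminus D \to Z$ is affine because $Z$ has affine diagonal.
Hence $D$ has pure codimension one.
It is a Cartier divisor since $Z$ is smooth.

Choose a dense, affine open subscheme $D_0 \subset D$, and let $z$ be a generic
point of $D \setminus D_0$.
Let $U \to Z$ be an \'etale morphism from a scheme, with a point $u$ over $z$.
The local ring $\OO_{U,u}$ has dimension at least two, so it has infinitely many
prime ideals of height one.
Choose one which does not contain the equation of $D$.
Its image in $|Z|$ is the generic point of a prime divisor which contains $z$ and is
not a component of $D$.
Let $E$ be the sum of these divisors over all $z$.
Then $D \setminus E = D_0 \setminus E$, and this scheme is affine because the
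inclusion $Z \setminus E \to Z$ is affine.
\end{proof}

\begin{lemma}
\label{lem:cd}
In the setting of Lemma~\ref{lem:divisors}, let $\FF$ be a quasi-coherent sheaf on
$Z' = Z \setminus E$.
Then $H^i(Z', \FF) = 0$ for $i \geq 2$.
If $\FF$ vanishes outside $D$, then also $H^1(Z', \FF) = 0$.
\end{lemma}
\begin{proof}
Assume first that $\FF$ vanishes outside $D$.
Then $\FF$ is the union of its subsheaves killed by the powers of the ideal of $D$.
Each of these is a finite extension of quasi-coherent sheaves on the affine scheme
$D \setminus E$.
Hence $\FF$ has no higher cohomology.

In general, consider the affine open immersion $j\colon Z' \setminus D \to Z'$.
Its source is affine, so $j_*j^*\FF$ has no higher cohomology.
The kernel and the cokernel of $\FF \to j_*j^*\FF$ vanish outside $D$.
The statement now follows from the long exact sequences in cohomology.
\end{proof}

\begin{proposition}
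\label{prop:codim-one}
Let $X$ be a smooth quotient stack of finite type over $k$ with affine diagonal.
Then there are a torsor $T \to X$ under a linear algebraic group and functions
$c, d \in \Gamma(T, \OO_T)$ with the following properties:
\begin{enumerate}
\item $T$ is a smooth algebraic space with affine diagonal;
\item $T_c$ and $T_d$ are affine schemes;
\item the complement of $T_c \cup T_d$ has codimension at least two.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z \to X$ be a $\GL_r$-torsor such that $Z$ is an algebraic space.
Then $Z$ is smooth, and it has affine diagonal because it is affine over $X$.
Choose $D$ and $E$ as in Lemma~\ref{lem:divisors}.

Consider a vector bundle $\VV$ of constant rank $m$ on $X$ and a class
$\alpha \in H^1(X, \VV)$.
Let $T(\VV, \alpha) \to X$ be the fiber product of the bundle of bases of $\VV$ with
the $\VV$-torsor of class $\alpha$.
This is a torsor under $\mathbb{G}_a^m \rtimes \GL_m$, on which both $\VV$ and
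$\alpha$ become trivial.
Let $p\colon T_\infty \to X$ be the fiber product over $X$ of $Z$ and all the
$T(\VV, \alpha)$, taken over a set of representatives of the pairs $(\VV, \alpha)$.
Then $T_\infty$ is an algebraic space which is affine and flat over $Z$.
It is the limit of the finite subproducts which contain the factor $Z$.
Each of these is a torsor over $X$ under a linear algebraic group.

We claim that every line bundle on $Z$ becomes trivial on $T_\infty$.
Indeed, $Z$ is open in the total space $M$ of the vector bundle on $X$ associated to
the representation of $\GL_r$ on $r \times r$ matrices.
Since $M$ is smooth, every line bundle on $Z$ extends to $M$.
Every line bundle on $M$ is pulled back from $X$.
This follows by smooth descent from the homotopy invariance of units and line
bundles on regular schemes.
Finally, line bundles on $X$ become trivial on $T_\infty$ by construction.
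It follows that the preimages of $D$ and $E$ in $T_\infty$ are defined by global
functions $c$ and $d$.
The open subspace $(T_\infty)_c$ is affine, because it is affine over
$Z \setminus D$.

Next we show that $H^1(T_\infty, \OO) = 0$.
The coordinate ring of a linear algebraic group is the union of its finite
dimensional subrepresentations.
Therefore $p_*\OO$ is a filtered colimit of vector bundles of constant rank.
So a class $\beta$ in $H^1(T_\infty, \OO) = H^1(X, p_*\OO)$ is the image of some
$\alpha \in H^1(X, \VV)$ under a morphism $\VV \to p_*\OO$.
In other words, $\beta$ is the image of $p^*\alpha$ under the adjoint morphism
$p^*\VV \to \OO$.
But $p^*\alpha = 0$.

Now we prove that $T' = (T_\infty)_d$ is affine.
We have $H^1(T', \OO) = 0$ by localization.
Since $T'$ is affine over $Z \setminus E$, Lemma~\ref{lem:cd} applies to the direct
images of quasi-coherent sheaves on $T'$.
Let $\FF$ be such a sheaf, and let $\GG \subset \FF$ be the subsheaf generated by
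the global sections.
Then $\GG$ is a quotient of a direct sum of copies of $\OO$, and the kernel has no
cohomology in degree two.
Hence $H^1(T', \GG) = 0$.
On the other hand, $T'_c$ is affine and $\Gamma(T'_c, \FF) = \Gamma(T', \FF)_c$.
So $\FF/\GG$ vanishes on $T'_c$, which gives $H^1(T', \FF/\GG) = 0$.
We conclude that $H^1(T', \FF) = 0$.
Thus $T'$ is affine by Theorem~\ref{thm:criteria}.\ref{it:serre}.

Let $T$ be a sufficiently large finite subproduct.
Then $c$ and $d$ are defined on $T$ and cut out the preimages of $D$ and $E$.
Moreover, $T_c$ and $T_d$ are affine by Theorem~\ref{thm:criteria}.\ref{it:limit}.
The remaining properties hold because $T \to Z$ is smooth and affine.
\end{proof}

\section{Formal frames}
\label{sec:frames}

In this section, we recall the bundle of formal coordinate systems on a smooth
space, which goes back to Gelfand and Kazhdan \cite{gk}.
We then prove a lifting result for formal discs.

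\subsection{Jets and frames}
Fix an integer $n \geq 0$.
For a $k$-algebra $S$, we write $S[[t]] = S[[t_1, \ldots, t_n]]$, and we let $\ft$
denote the ideal $(t_1, \ldots, t_n)$.
Let $N \geq 2$.
The $S$-algebra automorphisms of $S[[t]]/\ft^N$ which preserve $\ft$ are the
$S$-points of a linear algebraic group $G_N$.
As a scheme, it is the product of $\GL_n$ and an affine space.
Every element of $G_N(S)$ lifts to an automorphism of $S[[t]]$ preserving $\ft$.

For an affine scheme $Y$ of finite type over $k$, we define affine schemes $J_N(Y)$
and $J(Y) = \lim J_N(Y)$ by
\[
J_N(Y)(S) = Y(S[[t]]/\ft^N), \qquad J(Y)(S) = Y(S[[t]]).
\]
The scheme $J_N(Y)$ is of finite type, and $G_N$ acts on it by reparametrization.

\begin{definition}
Let $T$ be a smooth algebraic space of finite type over $k$, of pure dimension $n$.
An \emph{$N$-frame} of $T$ over $S$ is a morphism $\Spec S[[t]]/\ft^N \to T$ whose
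differential along the zero section, relative to $S$, is an isomorphism.
We denote the functor of $N$-frames by $W_N(T)$.
The limit $W(T) = \lim W_N(T)$ is the functor of \emph{formal frames}.
\end{definition}

If $U \to T$ is \'etale, then $W_N(U) = W_N(T) \times_T U$.
Furthermore, we have $W_N(\Aff^n) = \Aff^n \times G_N$.
It follows that $W_N(T) \to T$ is a $G_N$-torsor.
In particular, $W(T)$ is an algebraic space which is affine over $T$.
If $U$ is affine, then $W(U)$ is an open subscheme of $J(U)$.

The rest of this section and the next one concern the following situation.

\begin{situation}
\label{sit}
Let $T$ be a smooth algebraic space of finite type over $k$, of pure dimension $n$
and with affine diagonal.
Let $\varphi\colon T \to Y = \Spec B$ be a morphism to an affine scheme of finite
type over $k$.
We assume that $\varphi$ is an isomorphism over an open subscheme
$Y^\circ \subset Y$, and that the complement of $\varphi^{-1}(Y^\circ)$ has
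codimension at least two in $T$.
Composition with $\varphi$ defines a morphism
\[
\psi\colon W(T) \to J(Y).
\]
\end{situation}

The following example illustrates how $\psi$ recovers what is lost under $\varphi$.

\begin{example}
Let $T = \Spec k[b, u, v]$, let $Y = \Spec k[u, v, x, y]/(xv - yu)$, and let
$\varphi$ be given by $x = bu$ and $y = bv$.
Then $\varphi$ contracts the $b$-axis.
On $T$, we have the identity
\[
(\mathrm{d}x - b\,\mathrm{d}u) \wedge (\mathrm{d}y - b\,\mathrm{d}v) = 0.
\]
Evaluate it on two of the tangent vectors of a frame, in the open locus where
$\mathrm{d}u \wedge \mathrm{d}v$ does not vanish on them.
The result is a monic quadratic equation for $b$ whose coefficients are pulled back
from an open subscheme of $J(Y)$.
\end{example}

\subsection{Lifting formal discs}
Let $U = \Spec C$ be an affine scheme with \'etale morphisms $U \to T$ and
$U \to \Aff^n$.
The second morphism gives a section of $W(U) \to U$.
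Thus any morphism $\Spec \Lambda \to U$ determines a formal frame, which we view as
a homomorphism
\[
\gamma_0\colon C \to \Lambda[[t]].
\]
It sends a function to its Taylor series in the given coordinates.
We use the same symbol for its composition with $\Lambda[[t]] \to S[[t]]$ when $S$
is a $\Lambda$-algebra.

\begin{proposition}
\label{prop:lifting}
Let $u$ be a point of $U$.
Then there are a dense, affine open subscheme $\Spec \Lambda$ of the reduced closure
of $u$ and an integer $N \geq 2$ with the following property.

Let $S$ be a $\Lambda$-algebra, and let $\pi \in S$ be either zero or a
non-zero-divisor.
Assume that $S$ is $\pi$-adically complete.
Let $y\colon B \to S[[t]]$ be a homomorphism of $k$-algebras which is congruent to
$\gamma_0|_B$ modulo $(\pi) + \ft^N$.
Then $y$ extends to a homomorphism $\gamma\colon C \to S[[t]]$ which is congruent to
$\gamma_0$ modulo $(\pi) + \ft^2$.
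In particular, $\gamma$ is a formal frame.
\end{proposition}

The proof combines Newton's method with the Artin--Rees lemma, as in the
approximation theorems of Tougeron \cite{tougeron} and Elkik \cite{elkik}.
The hypothesis on the codimension is what makes the obstructions vanish.

\begin{proof}
Write $C = B[x_1, \ldots, x_r]/I$, and let $F$ be a column vector of $m$ generators
of $I$.
Let $\delta$ be the Jacobian matrix of $F$ with respect to the variables $x_i$.
Let $\rho$ be an $l \times m$ matrix over $B[x_1, \ldots, x_r]$ whose rows generate
the relations among the entries of $F$.
In particular, $\rho F = 0$.
We claim that the sequence
\begin{equation}
\label{eq:complex}
0 \to C^r \xrightarrow{\ \delta\ } C^m \xrightarrow{\ \rho\ } C^l
\end{equation}
is exact.
Indeed, the kernel of $\rho$ is $\Hom_C(I/I^2, C)$, and $\delta$ is dual to the
conormal map $I/I^2 \to C^r$.
The conormal map is an isomorphism where $U \to Y$ is \'etale, and hence outside a
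subset of codimension at least two.
Since $C$ is regular, its dual is an isomorphism everywhere.

\smallskip\noindent
\emph{Step 1: uniform estimates.}
Let $\Lambda$ be, for the moment, the coordinate ring of the closure of $u$.
Denote the images of $\delta$ and $\rho$ under $\gamma_0$ by $\delta_0$ and
$\rho_0$.
The associated graded modules of their cokernels, for the $\ft$-adic filtration, are
finitely generated over $\Lambda[t_1, \ldots, t_n]$.
By generic freeness, they become flat over $\Lambda$ once we invert a non-zero
element of $\Lambda$.
This fixes our choice of $\Lambda$.
For every $j$, the cokernels of $\delta_0$ and $\rho_0$ modulo $\ft^j$ are now flat
over $\Lambda$.
Hence the formation of their kernels modulo $\ft^j$ commutes with any base change
$\Lambda \to S$.

The homomorphism $\gamma_0\colon C \to \Lambda[[t]]$ is flat, since $\Lambda[[t]]$
is a completion of $\Lambda \otimes_k C$.
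So \eqref{eq:complex} remains exact over $\Lambda[[t]]$.
By the Artin--Rees lemma, there is an integer $e \geq 1$ such that the following
statements hold for all $j$ and all vectors $v$ and $a$ over $\Lambda[[t]]$:
\begin{align}
\rho_0 v \equiv 0 \bmod \ft^{j+e}
&\quad\Longrightarrow\quad
v \equiv \delta_0 a' \bmod \ft^j \text{ for some } a',
\label{eq:ar1}\\
\delta_0 a \equiv 0 \bmod \ft^{j+e}
&\quad\Longrightarrow\quad
a \equiv 0 \bmod \ft^j.
\label{eq:ar2}
\end{align}
These are statements about the kernels modulo $\ft^{j+e}$.
Therefore they hold over $S[[t]]$ for every $\Lambda$-algebra $S$, with the same
$e$.

It follows that $\ker \rho_0 = \im \delta_0$ over $S[[t]]$.
Indeed, if $\rho_0 v = 0$, then \eqref{eq:ar1} gives vectors $a_j$ with
$v \equiv \delta_0 a_j \bmod \ft^j$.
They form a Cauchy sequence by \eqref{eq:ar2}.

We put $N = 2e + 1$.
Given $y$ as in the statement and a vector $\xi \in S[[t]]^r$, we write $F(\xi)$,
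$\delta(\xi)$ and $\rho(\xi)$ for the values at $x = \xi$, with $y$ applied to the
coefficients.
Extending $y$ to $C$ amounts to solving $F(\xi) = 0$.

\smallskip\noindent
\emph{Step 2: the case $\pi = 0$.}
The vector $\xi_0 = \gamma_0(x)$ satisfies $F(\xi_0) \equiv 0 \bmod \ft^N$.
Assume that we have found $\xi$ with
\[
\xi \equiv \xi_0 \bmod \ft^{e+1}, \qquad F(\xi) \equiv 0 \bmod \ft^j
\]
for some $j \geq N$.
Then $\delta(\xi) \equiv \delta_0$ and $\rho(\xi) \equiv \rho_0$ modulo $\ft^{e+1}$.
Since $\rho(\xi)F(\xi) = 0$, we get $\rho_0 F(\xi) \equiv 0 \bmod \ft^{j+1+e}$.
By \eqref{eq:ar1}, there is a vector $a$ with
$F(\xi) \equiv \delta_0 a \bmod \ft^{j+1}$.
By \eqref{eq:ar2}, it satisfies $a \equiv 0 \bmod \ft^{j-e}$.
Since $2(j - e) \geq j + 1$, Taylor's formula gives
\[
F(\xi - a) \equiv F(\xi) - \delta(\xi)a \equiv F(\xi) - \delta_0 a \equiv 0
\mod \ft^{j+1}.
\]
Moreover, $\xi - a \equiv \xi_0 \bmod \ft^{e+1}$, because $j - e \geq e + 1$.
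We may therefore iterate.
The resulting sequence converges $\ft$-adically to a solution which is congruent to
$\xi_0$ modulo $\ft^{e+1}$.

\smallskip\noindent
\emph{Step 3: the case where $\pi$ is a non-zero-divisor.}
Put $\bar S = S/\pi S$.
By Step~2, the reduction of $y$ extends to a homomorphism
$\bar\gamma\colon C \to \bar S[[t]]$ which is congruent to $\gamma_0$ modulo
$\ft^2$.
The formal frames $\bar\gamma$ and $\gamma_0$ have the same origin, so they differ
by an automorphism of $\bar S[[t]]$.
By Step~1, the base change of \eqref{eq:complex} along $\bar\gamma$ is thus exact at
its term of rank $m$.

Let $\xi \in S[[t]]^r$ be a lift of $\bar\gamma(x)$, and assume that
$F(\xi) = \pi^j v$ with $j \geq 1$.
Then $\rho(\xi)v = 0$, since $\pi$ is a non-zero-divisor on $S[[t]]$.
By exactness, there is a vector $a$ with $v \equiv \delta(\xi)a \bmod \pi$.
Hence
\[
F(\xi - \pi^j a) \equiv 0 \mod \pi^{j+1}.
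\]
Iterating, we obtain a solution which lifts $\bar\gamma(x)$, because $S[[t]]$ is
$\pi$-adically complete.
\end{proof}

\section{Quasi-affineness of frame bundles}
\label{sec:quasi-affine}

In this section, we prove that the frame bundles of $T$ are quasi-affine in
Situation~\ref{sit}.
We do this by studying the morphism $\psi\colon W(T) \to J(Y)$ through valuative
criteria.
Until Theorem~\ref{thm:frames}, we assume that $k$ is algebraically closed.
Recall that a valuation ring with algebraically closed fraction field is henselian
and has algebraically closed residue field.
Every valuation ring is dominated by one of this kind.

The assumption on the diagonal of $T$ enters through the following lemma.

\begin{lemma}
\label{lem:injective}
The morphism $\psi$ is universally injective and separated.
\end{lemma}
\begin{proof}
Let $U \to T$ be an \'etale surjection from an affine scheme.

Consider two points of $W(T)$ over an algebraically closed field $K$ which have the
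same image under $\psi$.
They lift to $W(U)$, so they are induced by flat morphisms
$\gamma, \gamma'\colon \Spec K[[t]] \to T$ with $\varphi\gamma = \varphi\gamma'$.
These morphisms agree on the preimage of $Y^\circ$.
By flatness, the complement of this preimage has codimension at least two.
The equalizer of $\gamma$ and $\gamma'$ is affine over $\Spec K[[t]]$, because $T$
has affine diagonal.
Its section over the preimage of $Y^\circ$ therefore extends to all of
$\Spec K[[t]]$.
Hence $\gamma = \gamma'$, and $\psi$ is universally injective.

The morphism $\psi$ is quasi-separated.
By the valuative criterion, it is separated provided that it is injective on points
with values in any valuation ring $R$.
We may assume that the fraction field of $R$ is algebraically closed.
Let $\kappa$ be the residue field.
Two $R$-points with the same image agree over $\kappa$, by what we just proved.
Since $R$ is henselian and $W(U) \to W(T)$ is \'etale, they lift to morphisms
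$\gamma, \gamma'\colon \Spec R[[t]] \to U$ which agree on $\Spec \kappa[[t]]$.
These are morphisms over $Y$, and their equalizer is a closed subscheme of
$\Spec R[[t]]$.
Over $Y^\circ$ it is also open, since $U \to Y$ is \'etale there.
It contains the generic point of $\Spec \kappa[[t]]$, which lies over $Y^\circ$.
So the equalizer contains a non-empty open subscheme.
Since $R[[t]]$ is a domain, we conclude that $\gamma = \gamma'$.
\end{proof}

Let $R$ be a valuation ring and $y\colon \Spec R \to J(Y)$ a morphism.
We write $W_R$ for the base change of $W(T)$ along $y$.
By Lemma~\ref{lem:injective}, there is at most one point of $|W_R|$ over each prime
ideal $\fp \subset R$.
We denote it by $w_\fp$ when it exists.

\begin{proposition}
\label{prop:valuative}
Assume that $w_\fm$ exists, where $\fm$ is the maximal ideal of $R$.
Then $w_\fp$ exists for every prime ideal $\fp$, and $w_\fp$ specializes to
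$w_{\fp'}$ whenever $\fp \subset \fp'$.
\end{proposition}

The scheme $J(Y)$ is not noetherian, so we have to allow valuations of arbitrary
rank.
We handle them by cutting $\Spec R$ at a prime ideal and completing one of the
pieces, a device which is familiar from \cite{bm}.

\begin{proof}
Let $x \in |T|$ be the image of $w_\fm$.
We use induction on the codimension of $x$.
An extension of valuation rings induces a surjection on spectra.
So we may assume that the fraction field of $R$ is algebraically closed.

Choose an affine scheme $U$ with \'etale morphisms to $T$ and to $\Aff^n$, and a
point $u \in U$ over $x$.
Let $\Lambda$ and $N$ be as in Proposition~\ref{prop:lifting}.
We reparametrize the frame $\gamma_0$ and compose with $\varphi$.
This gives a $G_N$-equivariant morphism
\[
\mu\colon \Spec \Lambda \times G_N \to J_N(Y)
\]
from an integral scheme.
Let $\Sigma$ be the closure of its image, with the reduced structure.
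There is a dense, smooth open subscheme $\Sigma^\circ \subset \Sigma$ over which
$\mu$ is faithfully flat.
Replacing it by the union of its translates, we may assume that $\Sigma^\circ$ is
stable under $G_N$.
Then $\mu^{-1}(\Sigma^\circ)$ is the preimage of a non-empty open subset of
$\Spec \Lambda$, and that subset contains $u$.
After a field extension, every frame with origin $x$ is a reparametrization of
$\gamma_0$ at $u$.
Hence
\begin{equation}
\label{eq:stratum}
\text{every point of $W(T)$ over $x$ maps into $\Sigma^\circ$.}
\end{equation}

Let $y_N\colon \Spec R \to J_N(Y)$ be the truncation of $y$.
By \eqref{eq:stratum}, it sends the closed point into $\Sigma^\circ$.
The ideal of $\Sigma$ is finitely generated, so it generates a principal ideal
$\pi R \subset \fm$.
The restriction of $y_N$ to $\Spec R/\pi R$ factors through $\Sigma^\circ$.
This point of $\Sigma^\circ$ lifts to an $R$-point, since $\Sigma^\circ$ is smooth
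and $R$ is henselian.
It lifts further to an $R$-point $(\lambda, g)$ of $\Spec \Lambda \times G_N$.
Indeed, any fppf covering of $\Spec R$ is refined by a finite flat one, and a reduced
irreducible component of the latter is a section.

We regard $R$ as a $\Lambda$-algebra via $\lambda$.
Lift $g$ to an automorphism of $R[[t]]$.
Reparametrizing $y$ by its inverse does not change $W_R$, up to isomorphism over
$\Spec R$ and over $T$.
Nor does it change the ideal $\pi R$.
So we may assume that the homomorphism $y\colon B \to R[[t]]$ is congruent to
$\gamma_0|_B$ modulo $(\pi) + \ft^N$.
Let $\widehat R$ be the $\pi$-adic completion of $R$.
It is a valuation ring.
Proposition~\ref{prop:lifting} provides a morphism
\begin{equation}
\label{eq:lift}
\Spec \widehat R \to W_R
\end{equation}
over $\Spec R$.
If $\pi = 0$, then this is a section, and we are done.

Assume that $\pi \neq 0$.
Then $\fq = \bigcap_j \pi^j R$ is a prime ideal which does not contain $\pi$, and
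$R/\fq \to \widehat R$ is an extension of valuation rings.
Hence \eqref{eq:lift} proves the proposition for all prime ideals which contain
$\fq$.
In particular, $w_\fq$ exists, and its image $x' \in |T|$ specializes to $x$.
Since $\pi \notin \fq$, the point $y_N(\fq)$ does not lie in $\Sigma$.
So $x' \neq x$ by \eqref{eq:stratum}, and $x'$ has smaller codimension than $x$.
The induction hypothesis applies to $R_\fq$.
It proves the proposition for all prime ideals which are contained in $\fq$.
This finishes the proof, because the prime ideals of $R$ are totally ordered and
specialization is transitive.
\end{proof}

We now return to an arbitrary base field.

\begin{theorem}
\label{thm:frames}
In Situation~\ref{sit}, the frame bundle $W_N(T)$ is a quasi-affine scheme for all
sufficiently large $N$.
\end{theorem}
\begin{proof}
Quasi-affineness may be checked after a field extension, so we may assume that $k$ is
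algebraically closed.
Put $W = W(T)$.
Let $w$ be a point of $W$, and let $A$ be the local ring of $J(Y)$ at $\psi(w)$.
We claim that the base change
\[
\psi_A\colon W_A \to \Spec A
\]
is a separated universal homeomorphism.

It is separated and universally injective by Lemma~\ref{lem:injective}.
For any prime ideal $\fp \subset A$, there is a valuation ring which dominates
$A/\fp$.
Its closed point maps to $\psi(w)$.
By Proposition~\ref{prop:valuative}, the point $\fp$ lies in the image of $\psi_A$.
So $\psi_A$ is surjective.

In particular, Proposition~\ref{prop:valuative} applies to every valuation ring over
$A$.
Let $S$ be an affine scheme over $A$.
Any specialization in $S$ is realized by a valuation ring, and therefore lifts along
the bijection $|W_S| \to |S|$.
Hence the image of a closed subset of $|W_S|$ is stable under specialization.
Since $W_S$ is quasi-compact, that image is also the image of an affine scheme.
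It is therefore closed.
This shows that $\psi_A$ is universally closed, and proves the claim.

By Theorem~\ref{thm:criteria}.\ref{it:homeo}, the space $W_A$ is affine.
It is the limit of the open subspaces $W_h$, where $h$ runs through the functions on
$J(Y)$ which do not vanish at $\psi(w)$.
By Theorem~\ref{thm:criteria}.\ref{it:limit}, one of these subspaces is affine.
Since $w$ was arbitrary, $W$ is covered by affine open subschemes of the form $W_h$
with $h \in \Gamma(W, \OO_W)$.
As $W$ is quasi-compact, it is a quasi-affine scheme.
We conclude by applying Theorem~\ref{thm:criteria}.\ref{it:limit} to
$W = \lim W_N(T)$.
\end{proof}

\begin{remark}
The theorem is false without the assumption on the diagonal.
Let $T$ be the affine plane with a doubled origin, and let $Y$ be the affine plane.
Then $\psi$ identifies the frames at the two origins, and no $W_N(T)$ is separated.
\end{remark}

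\section{The resolution property for regular stacks}
\label{sec:main}

In this section, we combine Proposition~\ref{prop:codim-one} with
Theorem~\ref{thm:frames} and obtain the results announced in the introduction.

\begin{theorem}
\label{thm:main}
Let $X$ be a regular algebraic stack of finite type over a field $k$.
Assume that $X$ is a quotient stack and has affine diagonal.
Then $X$ has the resolution property.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:easy}, it is enough to find a quasi-affine torsor over $X$ under a
linear algebraic group.
We may treat the connected components of $X$ separately.

Assume first that $X$ is smooth and connected.
Let $T \to X$, $c$ and $d$ be as in Proposition~\ref{prop:codim-one}, and let $H$ be
the structure group of $T$.
Then $T$ has pure dimension.
The coordinate rings of the affine schemes $T_c$ and $T_d$ are the localizations
$\Gamma(T, \OO_T)_c$ and $\Gamma(T, \OO_T)_d$, and they are finitely generated.
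So there is a finitely generated subalgebra $B \subset \Gamma(T, \OO_T)$, containing
$c$ and $d$, such that $T_c = \Spec B_c$ and $T_d = \Spec B_d$.
We are now in Situation~\ref{sit}, with $Y = \Spec B$ and $Y^\circ = Y_c \cup Y_d$.
By Theorem~\ref{thm:frames}, the frame bundle $W_N(T)$ is quasi-affine for some $N$.

The group $H$ acts on $W_N(T)$ by composition of frames with its action on $T$.
This action commutes with reparametrization.
Hence $W_N(T) \to X$ is a torsor under $H \times G_N$, as required.

In general, we spread out over the prime field $k_0$.
There are a finitely generated $k_0$-subalgebra $A \subset k$ and a quotient stack
$X_0$ of finite type over $A$, with affine diagonal, such that
$X = X_0 \otimes_A k$.
The generic fiber of $X_0 \to \Spec A$ is regular by faithfully flat descent.
Since $k_0$ is perfect, $X_0$ is smooth over $k_0$ along this fiber.
After inverting a non-zero element of $A$, we may assume that $X_0$ is smooth over
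$k_0$.
By the first part of the proof, each connected component of $X_0$ has a quasi-affine
torsor.
These torsors pull back to quasi-affine torsors along the affine morphism
$X \to X_0$.
\end{proof}

\begin{theorem}
\label{thm:spaces}
Let $X$ be a regular, quasi-separated algebraic space of finite type over a field.
Then $X$ has the resolution property if and only if its diagonal is affine.
\end{theorem}
\begin{proof}
An algebraic space is a quotient stack.
So one implication is Theorem~\ref{thm:main}.
The other one is part of Theorem~\ref{thm:totaro}.
\end{proof}

\begin{theorem}
\label{thm:orbifolds}
Let $X$ be a smooth Deligne--Mumford stack of finite type over a field.
Assume that $X$ has affine diagonal and contains a dense open substack which is an
algebraic space.
Then $X$ has the resolution property, and it is the quotient of a quasi-affine
scheme by a general linear group.
\end{theorem}
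\begin{proof}
A smooth Deligne--Mumford stack of finite type with separated diagonal and
generically trivial stabilizers is a quotient stack by \cite[Theorem~2.18]{ehkv}.
Hence Theorem~\ref{thm:main} applies.
The last statement follows from Theorem~\ref{thm:totaro}.
\end{proof}

We end with two consequences.
The first one extends Thomason's theorem on equivariant resolutions \cite{thomason},
over a field, from schemes to algebraic spaces.

\begin{corollary}
Let $Z$ be a regular algebraic space of finite type over $k$ with affine diagonal.
Let $G$ be an affine group scheme of finite type over $k$ which acts on $Z$.
Then every $G$-equivariant coherent sheaf on $Z$ is a quotient of a $G$-equivariant
vector bundle.
\end{corollary}
\begin{proof}
The quotient stack $[Z/G]$ is regular by faithfully flat descent.
Its diagonal is affine provided that the morphism $G \times Z \to Z \times Z$, given
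by the action and the projection, is affine.
This holds because the source is affine over $Z$ and the target has affine diagonal
over $Z$.
Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
Let $X$ be as in Theorem~\ref{thm:main}.
Then every coherent sheaf on $X$ has a finite resolution by vector bundles.
In particular, the algebraic $K$-theory of vector bundles on $X$ agrees with that of
coherent sheaves.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, a coherent sheaf has a possibly infinite resolution by
vector bundles.
The stack $X$ has a smooth covering by a regular scheme of finite dimension.
Hence all sufficiently high syzygies are locally free.
The statement about $K$-theory follows from Quillen's resolution theorem
\cite[\S 4]{quillen}.
\end{proof}

\end{document}
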